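# Stable gradings and local $L$-functions modulo $\ell$

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Heiermann, a supercuspidal representation of a Levi subgroup of a $p$-adic group supports a discrete series exactly when Harish-Chandra's $\mu$-function has a pole there whose order is the parabolic rank. Modulo a prime $\ell\ne p$ the order can exceed the rank, and induced representations can have cuspidal subquotients. We show that, for generic representations, the first phenomenon governs the second. For every quasi-split $p$-adic group, and every $\ell\neq p$ prime to the order of the Weyl group and to the degree of the splitting field, we determine the cuspidal support of the generic $\ell$-modular representations from the pole orders of the reduced $\mu$-function. The part of the distinguished unipotent orbits is taken by stable gradings of a Lie algebra built from the Langlands–Shahidi $L$-functions. No case of the local Langlands correspondence is assumed.

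&nbsp;

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field of order $q$, and $G$ the group of rational points of a quasi-split connected reductive $F$-group. Take a parabolic subgroup $P=MU$ and an irreducible supercuspidal complex representation $\sigma$ of $M$. The order of the pole of the $\mu$-function at $\sigma$ is at most the parabolic rank of $M$. Equality holds if and only if $i_P^G\sigma$ has an essentially square-integrable subquotient [H1], [O]. In [H2], Heiermann matched these poles with distinguished unipotent orbits in the centralizer of a hypothetical Langlands parameter of $\sigma$. In [H3] he showed that, for generic $\sigma$, the required hypothesis holds if $\sigma$ and its parameter have the same Langlands–Shahidi $L$-functions.

We treat the corresponding problem over $k=\overline{\mathbb F}_\ell$, $\ell\ne p$. There a cuspidal representation may be a subquotient of a properly induced one. Deciding when this happens is what separates the theory of cuspidal supports modulo $\ell$ from the complex one.

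Throughout we assume:

(ℓ) *The prime $\ell$ divides neither $p$, nor the order of the absolute Weyl group of $G$, nor the degree of the splitting field of $G$.*

Let $\sigma$ be an integral generic irreducible supercuspidal $\overline{\mathbb Q}_\ell$-representation of $M$. For a Levi subgroup $L\supseteq M$, the reduction modulo $\ell$ of $i_{P\cap L}^L\sigma$ has exactly one generic irreducible constituent $\pi_L$. Every generic irreducible $k$-representation of $G$ is of the form $\pi_G$ for some $(M,\sigma)$. Let $n(L)$ be the order of the pole at $\sigma$ of the reduction modulo $\ell$ of the $\mu$-function of $L$ (see **1.4**). With $A_L$ the split centre of $L$, put
$$d(L)=n(L)-\dim (A_M/A_L).$$

**Theorem.** *The representation $\pi_G$ is cuspidal if and only if $d(G)>d(L)$ for every proper Levi subgroup $L\supseteq M$. In general, let $L\supseteq M$ be minimal among the Levi subgroups at which $d$ attains its maximum. Then $(L,\pi_L)$ is the cuspidal support of $\pi_G$.*

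There is no condition on $p$ or on the depth of $\sigma$. The analogue of $d$ in characteristic $0$ is $\le 0=d(M)$, so there the same rule always returns $M$.

In section **2** we construct from the $L$-functions of $\sigma$ a complex Lie algebra with an automorphism. It replaces the parameter assumed in [H3], and reduction modulo $\ell$ turns it into a cyclically graded Lie algebra. In section **3** we detect the Jacquet modules of $\pi_G$ by traces of local coefficients. In section **4** we compute these traces as Euler characteristics on flag varieties, and find that $\pi_G$ is cuspidal exactly when the grading is stable. We close with examples and with the limits of the result.

For $\mathrm{GL}_n$ and its inner forms, the cuspidal subquotients were classified for all $\ell\neq p$ by Vignéras [Vg] and Mínguez–Sécherre [MS], using types. Dat [Da] related them to the $\mu$-function in corank one. For finite reductive groups, [GHM] gives a criterion of similar shape for the modular Steinberg representation. Cuspidal $k$-representations have been constructed by compact induction for classical groups with $p$ odd [KS] and for tame groups [Fi]. Non-nilpotent monodromy operators appear for $\mathrm{GL}_n$ in [KM]. The link between Whittaker functions and vector bundles on flag varieties is due to Reeder [Re], for complex unramified principal series. Restrictions on the parameters of generic Bernstein components, close to those of section **2**, are found in [HO] and [OS].

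&nbsp;

**1. Notations and preliminaries:**

**1.1.** Fix a Borel subgroup $TU_0$ and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_\ell$. The latter also fixes $\sqrt q\in k$. All Levi subgroups contain $T$. For such an $L$, let $\mathcal P(L)$ be the set of parabolic subgroups with Levi factor $L$.

Let $Y_L$ be the lattice dual to the group of rational characters of $L$, and $v_L:L\to Y_L$ the map given by the valuation. The torus $\hat A_L$ with character lattice $Y_L$ is the identity component of the group of Galois invariants in the centre of $\hat L$. We write its characters as $t\mapsto t^y$. A point $t$ defines the unramified character $\chi_t(g)=t^{v_L(g)}$, and $\chi_{\rm un}$ is the character defined by the generic point. If $M\subseteq L$, then $\hat A_L\subseteq \hat A_M$.

Let $R(L)\subset Y_L$ be the set of nonzero weights of $\hat A_L$ on $\mathrm{Lie}\,\hat G$. The group $W(L)=N_G(L)/L$ acts faithfully on $Y_L$, and its order is prime to $\ell$. The sign $\sim$ means equality up to a nonzero monomial.

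**1.2 Lemma:** *The index of $v_L(A_L)$ in $Y_L$ is prime to $\ell$, and no element of $R(L)$ lies in $\ell Y_L$.*

*Proof:* Let $X$ be the absolute cocharacter lattice of $T$, localized at $\ell$. Let $\Delta$ be the group of automorphisms of $X$ generated by the Galois group and the absolute Weyl group of $L$. By (ℓ) its order is prime to $\ell$, so the map $X^\Delta\to X_\Delta$ is bijective. This is the first assertion.

An element $\beta\in R(L)$ is the image of an absolute coroot. Let $\Delta'$ be generated by $\Delta$ and the corresponding reflection. The kernel of $X_\Delta\to X_{\Delta'}$ is a nonzero direct summand contained in $\mathbb Z_{(\ell)}\beta$. This gives the second assertion. $\square$

**1.3.** We use normalized induction $i_Q$ and Jacquet functors $r_Q$, $Q\in\mathcal P(L)$, over rings in which $p$ is invertible. They are exact and commute with extension of scalars. We need the following facts.

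(1.3.1) The functor $r_Q$ is left adjoint to $i_Q$ and right adjoint to $i_{\bar Q}$ [DHKM]. The unit $\eta:\rho\to r_Qi_{\bar Q}\rho$ is the inclusion of the contribution of the open cell in the geometric lemma.

(1.3.2) If $\tau$ is an irreducible $k$-representation of $L$, then $i_Q(\tau\otimes\chi_{\rm un})$ is irreducible over $k(Y_L)$ [Da, 5.1], [DHKM].

(1.3.3) An irreducible $k$-representation of $G$ embeds in some $i_Q\tau$ with $\tau$ irreducible and cuspidal. The pair $(L,\tau)$ is unique up to conjugacy and is called its cuspidal support [Vg, II.2].

Let $\psi$ be the generic character of $U_0$ given by an $F$-pinning and an additive character of $F$. For $L$ standard, let $\mathcal W_L$ be the functor of $(U_0\cap L,\psi)$-coinvariants. For other $L$ we transport it by a Tits representative of a Weyl group element. The choice does not matter, since a Tits representative which carries simple roots to simple roots respects their pinning. "Generic" means $\mathcal W_L\neq0$, and we put $\mathcal W=\mathcal W_G$. These functors are exact and commute with extension of scalars. By Rodier's theorem ([Ro], [CS]; the proof applies to our coefficient rings) there are natural isomorphisms

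(1.3.4) $\mathcal W\circ i_Q\simeq\mathcal W_L$ for all $Q\in \mathcal P(L)$.

**1.4.** Let $\sigma$ be as in the introduction. Its Whittaker functions have compact support modulo the centre and the maximal unipotent subgroup [CS], so the Whittaker functional is bounded on a finitely generated stable lattice. Thus $\mathcal W_M$ of this lattice is free of rank one.

By (1.3.4), the reduction of $i_{P\cap L}^L\sigma$ has one generic constituent $\pi_L$, and $\dim\mathcal W_L(\pi_L)=1$. By the Brauer–Nesbitt principle [Vg, II.5.11], $\pi_L$ depends neither on the lattice nor on $P$. The representation $\pi_M$ is cuspidal, and $\pi_G$ is the generic constituent of $i_Q\pi_L$ for every $Q\in\mathcal P(L)$.

(1.4.1) *The cuspidal support of $\pi_G$ is $(L,\pi_L)$ for some $L\supseteq M$.*

Indeed, if $\pi_G\subseteq i_Q\tau$ with $\tau$ cuspidal, then $\tau$ is a generic constituent of $r_Qi_P\pi_M$, and the geometric lemma applies.

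Every irreducible $k$-representation occurs in the reduction of an integral irreducible one [Da, 6.8], whose supercuspidal support is integral [DHKM]. So every generic irreducible $k$-representation is some $\pi_G$.

The function $t\mapsto\mu^L(\sigma\otimes\chi_t)$ is rational on $\hat A_M$. Up to a constant it is $f_1/f_2$, where $f_1,f_2\in\overline{\mathbb Z}_\ell[Y_M]$ have nonzero reductions. We define $n(L)$ as the multiplicity of $\bar f_2$ at $t=1$ minus that of $\bar f_1$.

**1.5.** For $\beta\in R(M)$, let $r_\beta$ be the representation of ${}^LM$ on the $\beta$-weight space of $\mathrm{Lie}\,\hat G$. Let $M_\beta$ be the Levi subgroup with $\hat A_{M_\beta}=(\ker\beta)^\circ$. Then $r_\beta$ is one of Shahidi's representations $r_i$ for $M\subset M_\beta$.

Let $\sigma_0$ be a unitary generic irreducible supercuspidal representation of $M$, and put $\sigma_t=\sigma_0\otimes\chi_t$. The first three facts below are in [Sh2, §§3, 7, 8] and [Sh1, §3]; see also [H3, 1.3 and 2.1].

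(1.5.1) One has $L(s,\sigma_t,r_\beta)=\prod_{u\in U_\beta}(1-ut^\beta q^{-s})^{-1}$, where $U_\beta$ is a finite subset of the unit circle and $U_{-\beta}=U_\beta^{-1}$. It is empty if $r_\beta=r_i$ with $i\geq3$. Moreover
$$\gamma(s,\sigma_t,r_\beta)\sim L(1-s,\sigma_t,r_{-\beta})/L(s,\sigma_t,r_\beta).$$
These $L$-functions are compatible with conjugation by $W(M)$.

(1.5.2) Let $t$ be unitary. The product of the $L(s,\sigma_t,r_\beta)$, for $\beta$ on a given ray, has at most a simple pole at $s=0$. Suppose that $L(s,\sigma_t,r_\beta)$ has a pole there. Then $W(M)$ contains a reflection $s_\beta:x\mapsto x-\langle\beta,x\rangle\beta^\vee$ of $X_*(\hat A_M)\otimes\mathbb R$ which fixes the class of $\sigma_t$. Also, the representation of $M_\beta$ induced from $\sigma_t\otimes\chi_{q^{-\beta^\vee/2}}$ has a generic square-integrable subrepresentation.

(1.5.3) One has $\mu^L(\sigma_t)\sim\prod_\beta\gamma(0,\sigma_t,r_\beta)$, where $\beta$ runs over the elements of $R(M)$ trivial on $\hat A_L$. For $Q\in\mathcal P(L)$, the local coefficient of the standard operator $i_{\bar Q}\rho\to i_Q\rho$, $\rho=i_{P\cap L}^L\sigma_t$, is
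$$\sim\prod_{\beta\in R(M),\ \langle\beta,\xi_Q\rangle>0}\gamma(0,\sigma_t,r_\beta).$$
Here $\xi_Q$ is a regular cocharacter of $\hat A_L$, and its chamber runs through all chambers as $Q$ runs through $\mathcal P(L)$.

(1.5.4) The $\gamma$-factors are multiplicative [Sh2, 3.5], [H3, 3.1]. If $\delta$ is generic and tempered, then $L(s,\delta,r_i)$ is holomorphic for $\mathrm{Re}\,s>0$ [HO]. Equivalently, $\gamma(s,\delta,r_i)$ has no zero there.

**1.6.** Let $\mathfrak g=\bigoplus_{j\in\mathbb Z/e}\mathfrak g_j$ be a graded complex reductive Lie algebra, and $H$ a connected group with Lie algebra $\mathfrak g_0$ acting on it. A Cartan subspace is a maximal abelian subspace of $\mathfrak g_1$ consisting of semisimple elements. We use three results of Vinberg [Vi].

- All Cartan subspaces are conjugate under $H$.
- An element of $\mathfrak g_1$ is nilpotent if and only if $0$ lies in the closure of its orbit.
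- If $\mathfrak g_1$ has no nonzero semisimple element, then it consists of finitely many nilpotent orbits.

A nonzero nilpotent element of $\mathfrak g_1$ lies in an $\mathfrak{sl}_2$-triple whose neutral element is in $\mathfrak g_0$.

&nbsp;

**2.** We first show that the $L$-functions of $\sigma_0$ come from a Lie algebra.

Put $E=X_*(\hat A_M)\otimes\mathbb R$, and write $\sigma_x$ for the twist of $\sigma_0$ by $\exp(2\pi ix)$, $x\in E$. Let $\Phi$ be the set of affine functions $\beta+c$ on $E$ with $\beta\in R(M)$ and $\exp(2\pi ic)\in U_\beta$. Then $L(s,\sigma_x,r_\beta)$ has a pole at $s=0$ if and only if some element of $\Phi$ with gradient $\beta$ vanishes at $x$.

**2.1 Lemma:** *The set $\Phi$ is a reduced affine root system, in the sense of [Ma], on the quotient of $E$ by the common kernel of its gradients.*

*Proof:* There are finitely many gradients, and for each of them the constants form a discrete set. By the first assertion of (1.5.2), no two distinct elements of $\Phi$ are positive multiples of each other.

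Let $a\in\Phi$ have gradient $\beta$, and put $s_a(x)=x-a(x)\beta^\vee$. Applying (1.5.2) at a zero of $a$ gives
$$s_\beta\sigma_x\simeq\sigma_{s_a(x)}\qquad(x\in E).\tag{2.1.1}$$
Hence $s_a$ preserves $\Phi$.

It remains to prove that $\langle\beta',\beta^\vee\rangle\in\mathbb Z$ for the gradient $\beta'$ of any $a'\in\Phi$. If $\beta'$ is proportional to $\beta$, the ratio is $\pm1$, $\pm2$ or $\pm\frac12$ by (1.5.1), and we are done.

Otherwise choose $x$ with $a(x)=a'(x)=0$. Let $S$ be the set of those gradients of elements of $\Phi$ vanishing at $x$ which lie on the line $\beta'+\mathbb R\beta$. For real $y$, let $m(y)$ be the number of $\lambda\in S$ with $\langle\lambda,\beta^\vee\rangle=2y$. As $s_\beta$ preserves $S$, the function $m$ is even.

Let $\delta$ be the square-integrable representation of $M_\beta$ that (1.5.2) attaches to $\sigma_x$. Consider its $\gamma$-factor for the weight $\beta'|_{\hat A_{M_\beta}}$. By multiplicativity this factor is
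$$\sim\prod_{\lambda\in R(M)\cap(\beta'+\mathbb R\beta)}\gamma\big(s+\tfrac12\langle\lambda,\beta^\vee\rangle,\sigma_x,r_\lambda\big).$$
Its order at a real point $s$ is $m(-s)-m(1-s)$. So (1.5.4) gives $m(y)\le m(y-1)$ for all $y>0$.

Suppose that $m$ is nonzero at a point outside $\frac12\mathbb Z$. Then it is nonzero at four distinct points $\pm y_0$, $\pm(1-y_0)$, with $0<y_0<\frac12$. This gives four vectors of $S$, pairwise non-proportional, and neither proportional nor orthogonal to $\beta$. Their reflections and $s_\beta$ generate a finite group which preserves a plane lattice and has at least five mirrors. It is therefore dihedral of order $12$.

It follows that one of the four vectors makes an angle $\pi/3$ with $\beta$. Its ray contains a conjugate of $\beta$ under this group. Since $\Phi$ is reduced, the vector equals this conjugate, and so it has $y=\frac12$. This is a contradiction. $\square$

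**2.2 Proposition:** *After a unitary unramified twist of $\sigma_0$, there are a complex reductive Lie algebra $\mathfrak h$, an automorphism $\theta$ of finite order prime to $\ell$, and an action of $\hat A_M$ commuting with $\theta$, with the following properties.*

*(i) The action comes from an identification of $\mathrm{Lie}\,\hat A_M$ with a Cartan subalgebra of $\mathfrak h^\theta$. Its zero weight space is a Cartan subalgebra of $\mathfrak h$.*

*(ii) The other weights lie in $R(M)$, and for all $\beta\in R(M)$,*
$$L(s,\sigma_t,r_\beta)=\det(1-q^{-s}\theta t\mid\mathfrak h_\beta)^{-1}.$$

*Proof:* By the classification in [Ma], an irreducible component $\Phi_1$ of $\Phi$ is the system of real roots of a loop algebra, possibly twisted [K, ch. 6–8]. Thus, for a suitable origin, there are a simple Lie algebra $\mathfrak s$, a diagram automorphism $\vartheta$ of order $b\le3$ and a constant $c>0$ such that
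$$\Phi_1=\{\beta+jc\ :\ \beta\neq0,\ j\in\mathbb Z,\ \exp(2\pi ij/b)\text{ is an eigenvalue of }\vartheta\text{ on }\mathfrak s_\beta\}.$$
Here $\mathfrak s_\beta$ is a weight space for a Cartan subalgebra of $\mathfrak s^\vartheta$, and the eigenvalues on it are simple. The gradients of different components span independent subspaces, so one origin serves for all components. We twist $\sigma_0$ accordingly.

The smallest positive constant by which $\Phi_1$ can be translated into itself is $bc$. As $\Phi_1+1=\Phi_1$, we have $bc=1/f$ for a positive integer $f$. Let $\theta$ act on $\mathfrak s^f$ by
$$(y_1,\dots,y_f)\mapsto(\vartheta y_f,y_1,\dots,y_{f-1}).$$
Its eigenvalues on the $\beta$-weight space are the $f$-th roots of those of $\vartheta$, that is, the elements of $U_\beta$. Let $\mathfrak h$ be the sum of these algebras over all components and of a centre, fixed by $\theta$, which is the complexified common kernel of the gradients. Then (i) and (ii) hold.

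The Weyl group of $\mathfrak s^\vartheta$ is a subgroup of $W(M)$ of order divisible by $2$ and by $b$. So $\ell\nmid 2b$. Take $a\in\Phi_1$ with gradient $\beta$. Applying (2.1.1) to $a$ and to $a+1/f$ shows that the twist by $t=\exp(2\pi i\beta^\vee/f)$ fixes $\sigma_0$. So $\chi_t$ is trivial on $A_M$, and $t$ has order prime to $\ell$ by **1.2**. Since $t^\beta=\exp(4\pi i/f)$, we get $\ell\nmid f$. $\square$

**2.3.** Write our integral representation as $\sigma=\sigma_{t_0}$, with $\sigma_0$ as in **2.2**. The automorphism $\theta t_0$ of $\mathfrak h$ is semisimple, and its eigenvalues are $\ell$-adic units.

To see the latter, let $\beta$ be a nonzero weight of $\mathfrak h$. Choose a unitary $t_1$ with $t_1^{-\beta}\in U_\beta$, so that $t_1^\beta$ is a root of unity. By (1.5.2), $s_\beta\sigma\simeq\sigma\otimes\chi_{t'}$ with $t'^\beta=(t_1/t_0)^{2\beta}$. The central characters of $\sigma$ and $s_\beta\sigma$ are integral. Hence $t'^\beta$ is a unit, and so is $t_0^\beta$.

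Let $e$ be the order of $q$ in $k^\times$. For $j\in\mathbb Z/e$, let $\mathfrak g_j$ be the sum of the eigenspaces of $\theta t_0$ whose eigenvalue reduces to $q^j$. Put
$$\mathfrak g=\bigoplus_{j\in\mathbb Z/e}\mathfrak g_j .$$
This is the fixed algebra of a finite group of automorphisms of $\mathfrak h$, so it is a graded *complex* reductive Lie algebra. As $\theta$ has order prime to $\ell$, the space $\mathrm{Lie}\,\hat A_M$ is a Cartan subalgebra of $\mathfrak g_0$. Up to isogeny, we regard $\hat A_M$ as a maximal torus of the group $H$ of **1.6**.

By (1.5.1) and **2.2**,
$$\gamma(0,\sigma\otimes\chi_t,r_\beta)\sim\frac{\det(1-\theta t_0t\mid\mathfrak h_\beta)}{\det(1-q^{-1}\theta t_0t\mid\mathfrak h_{-\beta})}.$$
Up to a unit at $t=1$, the right side reduces modulo $\ell$ to
$$(1-t^\beta)^{\dim\mathfrak g_{0,\beta}-\dim\mathfrak g_{1,-\beta}}.\tag{2.3.1}$$

Let $\mathfrak g^L$ be the centralizer of $\hat A_L$ in $\mathfrak g$, and let $a(L)$ be the dimension of the Cartan subspaces of $\mathfrak g_1^L$. In particular $a(M)=\dim\mathfrak g_1^M$. By **1.2**, the function $1-t^\beta$ has multiplicity one at $t=1$ over $k$. So (1.5.3) and (2.3.1) give
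$$d(L)=\dim\mathfrak g^L_1-\dim\mathfrak g_0^L+\dim\hat A_L-a(M).\tag{2.3.2}$$

We call $L$ *stable* if the centralizer in $\mathfrak g_0^L$ of a Cartan subspace of $\mathfrak g^L_1$ is $\mathrm{Lie}\,\hat A_L$. Modulo the centre, this is the notion of stable grading of [RLYG]. The group $M$ is always stable.

&nbsp;

**3.** We now express the Jacquet modules of a generic $k$-representation through local coefficients.

**3.1.** Let $Q\in\mathcal P(L)$. Call a smooth representation $\rho$ of $L$ over a ring $B$ *regular* if some element of $B[A_L]$ acts as $1$ on $\rho$ and as $0$ on the cokernel of $\eta:\rho\to r_Qi_{\bar Q}\rho$. This element is then the unique $L$-equivariant retraction of $\eta$. By Frobenius reciprocity it gives a map
$$J(\rho):i_{\bar Q}\rho\to i_Q\rho .$$
This is the algebraic construction of the standard intertwining operator [W, IV.1], [Da, §7]. It is natural in $\rho$ and commutes with extension of scalars. Through (1.3.4), $\mathcal W(J(\rho))$ is an endomorphism $c_Q(\rho)$ of $\mathcal W_L(\rho)$. Over $\mathbb C$ it is the inverse of the local coefficient, up to a monomial.

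For the rest of this section, suppose that $\tau=\pi_L$ is cuspidal. Let $\mathcal A$ be the completion of $k[Y_L]$ at $t=1$, with maximal ideal $\mathfrak m$ and fraction field $\mathcal K$. The conjugates of $\tau\otimes\chi_{\rm un}$ under $W(L)$ have distinct central characters. So this representation is regular over $k(Y_L)$, and we put $c_Q=c_Q(\tau\otimes\chi_{\rm un})\in\mathcal K$.

Let $W_\tau$ be the stabilizer in $W(L)$ of the class of $\tau$. For a subgroup $W'\subseteq W(L)$, write $\mathrm{Tr}_{W'}=\sum_{w\in W'}w$ for the trace on $\mathcal K$.

**3.2 Proposition:** *One has $\mathrm{Tr}_{W_\tau}(zc_Q)\in\mathcal A$ for all $z\in\mathcal A$. The representation $\pi_G$ embeds in $i_Q\tau$ if and only if one of these traces is a unit.*

*Proof:* Put $I=i_Q(\tau\otimes\chi_{\rm un})$, with coefficients in $\mathcal A$, and $N=r_QI$. By the geometric lemma, $N$ is filtered by the conjugates of $\tau\otimes\chi_{\rm un}$. Hence $N$ is torsion free and
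$$N\otimes\mathcal K=\bigoplus_{w\in W(L)}\rho_w,\qquad \rho_w=w^{-1}\tau\otimes(w\circ\chi_{\rm un}).$$

*Step 1: operators on $N$.* All elements of $k^\times$ have order prime to $\ell$. By **1.2** there is therefore a lattice $\Lambda\subset A_L$ which acts trivially on all conjugates of $\tau$, and which $v_L$ embeds in $Y_L$ with index prime to $\ell$.

The $\mathcal A$-algebra $C\subseteq\mathrm{End}(N)$ generated by $\Lambda$ is a local subalgebra of $\prod_w\mathcal A$. It is complete, and $\Lambda$ acts by principal units. So the action of $\Lambda$ extends uniquely to a homomorphism from $Y_L$ to the principal units of $C$. This in turn extends to a continuous $k$-algebra homomorphism $u:\mathcal A\to C$. On $\rho_w$, the operator $u(z)$ is multiplication by $w(z)$.

Let $g\in L$ act on $N$ by $g\,u(\chi_{\rm un}(g))^{-1}$. For this modified action, $N$ is a $k[L]$-submodule of $\bigoplus_w w^{-1}\tau\otimes_k\mathcal K$, and hence semisimple. Let $\varepsilon$ be the projection onto its $\tau$-isotypic part.

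The operators $\varepsilon u(z)$ commute with the original action of $L$ and preserve every $\mathcal A[L]$-submodule of $N$. So they act compatibly on $r_QV$ for all $\mathcal A[G]$-subquotients $V$ of $I$. For such a $V$, let $\mathsf t_z(V)$ be the composite
$$\mathcal W(V)\to\mathcal W(i_Qr_QV)\simeq\mathcal W_L(r_QV)\xrightarrow{\ \varepsilon u(z)\ }\mathcal W_L(r_QV)\simeq\mathcal W(i_{\bar Q}r_QV)\to\mathcal W(V),$$
where the outer maps come from the two adjunctions. As $\mathcal W(I)$ is free of rank one, $\mathsf t_z(I)$ is an element of $\mathcal A$. By naturality, its class modulo $\mathfrak m$ is $\mathsf t_z(\pi_G)$.

*Step 2: computation over $\mathcal K$.* For $w\in W_\tau$, the projection onto $\rho_w$ and the inclusion of $\rho_w$ correspond by adjunction to maps
$$\phi_w:I\otimes\mathcal K\to i_Q\rho_w,\qquad \phi'_w:i_{\bar Q}\rho_w\to I\otimes\mathcal K .$$
The Frobenius adjoint of $\phi_w\phi_w'$ is a retraction of $\eta$, so $\phi_w\phi_w'=J(\rho_w)$. All the Whittaker spaces involved are lines. Hence the summand $\rho_w$ contributes $w(z)\,c_Q(\rho_w)$ to $\mathsf t_z(I)$.

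Now $\rho_w$ is obtained from $\tau\otimes\chi_{\rm un}$ by the automorphism $w$ of $\mathcal K$, so $c_Q(\rho_w)=w(c_Q)$. Therefore
$$\mathsf t_z(I)=\mathrm{Tr}_{W_\tau}(zc_Q).$$

*Step 3: computation on $\pi_G$.* We have $\varepsilon\, r_Q\pi_G=\tau\otimes D$, where $D$ is a finite-dimensional $\mathcal A$-module through $u$, and $g\in L$ acts by $\tau(g)\otimes u(\chi_{\rm un}(g))$. The representation $\pi_G$ embeds in $i_Q\tau$ if and only if $D\ne0$. If $D=0$, all the $\mathsf t_z(\pi_G)$ vanish.

Suppose that $D\neq0$. The map $\pi_G\to i_Q(\tau\otimes D)$ is nonzero, hence injective. So it sends a generator of $\mathcal W(\pi_G)$ to a nonzero vector $y\in D$. Put $D'=u(\mathcal A)y$. Then $\tau\otimes D'$ is a nonzero subrepresentation of $r_Q\pi_G$. Thus $i_{\bar Q}(\tau\otimes D')\to\pi_G$ is nonzero, hence surjective. The induced map $D'\to\mathcal W(\pi_G)$ is surjective too, and this says that $\mathsf t_z(\pi_G)\neq0$ for some $z$. $\square$

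**3.3 Lemma:** *Up to a unit of $\mathcal A$,*
$$c_Q=\prod_{\lambda\in R(L),\ \langle\lambda,\xi_Q\rangle>0}(1-t^\lambda)^{\dim\mathfrak g_{1,-\lambda}-\dim\mathfrak g_{0,\lambda}},$$
*where the weight spaces are those of $\hat A_L$.*

*Proof:* Choose a sufficiently large discrete valuation ring $\mathcal O\subset\overline{\mathbb Z}_\ell$ with residue field $k$, and a lattice $\rho^0$ in $i_{P\cap L}^L\sigma$ induced from a lattice in $\sigma$. Let $B$ be the localization of $\mathcal O[Y_L]$ at the prime generated by a uniformizer of $\mathcal O$.

We claim that $\rho=\rho^0\otimes\chi_{\rm un}$ is regular over $B$. Take $g\in A_L$ strictly dominant for $Q$. On the contribution of a non-open cell, $g$ acts through a Weyl conjugate $g'$ on a Jacquet module of $\rho$. The orthogonal projection $v_L(g')$ is shorter than $v_L(g)$, and so differs from it. Thus the cokernel of $\eta$ is killed by a product of elements $g-c\,t^y$, with $c\in\mathcal O$ and $y\ne v_L(g)$. This product acts on $\rho$ by a unit of $B$, which proves the claim.

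It follows that $c_Q(\rho)\in B$. By exactness and naturality, its reduction is $c_Q$. Moreover $c_Q\neq0$, since $J(\tau\otimes\chi_{\rm un})$ is a nonzero map between irreducible representations by (1.3.2).

By (1.5.3), $c_Q(\rho)$ is a monomial times the product of the inverses of the quotients of determinants in **2.3**. Each quotient has nonzero reduction, so the coefficient of the monomial is a unit. The formula now follows from (2.3.1). $\square$

&nbsp;

**4.** It remains to evaluate the traces of **3.2** by means of the geometry of $\mathfrak g_1$.

**4.1 Lemma:** *(i) Every Levi subgroup $L'\supseteq M$ contains a stable $L\supseteq M$ with $a(L)=a(L')$. If $L'$ is stable, then $a(L)<a(L')$ whenever $M\subseteq L\subsetneq L'$.*

*(ii) Let $L$ be stable, $\mathfrak c$ a Cartan subspace of $\mathfrak g_1^L$, and $\mathfrak z$ its centralizer in $\mathfrak g$. Then $\mathrm{Lie}\,\hat A_L$ is a Cartan subalgebra of $\mathfrak z_0$, and $\mathfrak z_1=\mathfrak c\oplus V$ for a $\mathfrak z_0$-module $V$ without zero weight. For $\lambda\in R(L)$,*
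$$\dim\mathfrak g_{1,\lambda}-\dim\mathfrak g_{0,\lambda}=\dim V_\lambda-\dim\mathfrak z_{0,\lambda}.$$
*One has $a(L)=a(G)$ if and only if all elements of $V$ are nilpotent.*

*(iii) One has $d(L)\le a(L)-a(M)$, with equality if $L$ is stable. The minimal Levi subgroups at which $d$ attains its maximum are the stable $L$ with $a(L)=a(G)$.*

*Proof:* (i) We may take $L'=G$. Let $\mathfrak c$ be a Cartan subspace of $\mathfrak g_1$, and $S$ a maximal torus of its centralizer in $H$. After conjugation, $S\subseteq\hat A_M$. By maximality, $S$ is the identity component of the common kernel of the weights that occur in elements of $\mathfrak c$. So $S=\hat A_L$ for a Levi subgroup $L\supseteq M$. This $L$ is stable, and $\mathfrak c\subseteq\mathfrak g_1^L$.

Conversely, if $a(L)=a(G)$, then $\hat A_L$ centralizes a Cartan subspace of $\mathfrak g_1$. When $G$ is stable this forces $L=G$.

(ii) The algebra $\mathfrak z$ is graded and reductive, and $\mathfrak z_0^L=\mathrm{Lie}\,\hat A_L$ by stability. This gives the first claim.

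The derived algebra of $\mathfrak z^L$ has no part of degree $0$. It is therefore zero, because an automorphism of finite order of a nonzero semisimple Lie algebra has nonzero fixed vectors. Hence $\mathfrak z_1^L=\mathfrak c$, and we can take $V=[\mathfrak z,\mathfrak z]_1$. The subspace $\mathfrak c$ is a Cartan subspace of $\mathfrak g_1$ exactly when $V$ has no nonzero semisimple element. This proves the last claim.

A generic $x\in\mathfrak c$ has centralizer $\mathfrak z$. So $\mathrm{ad}\,x$ is bijective on $\mathfrak g/\mathfrak z$, and it induces an $\hat A_L$-equivariant isomorphism
$$\mathfrak g_0/\mathfrak z_0\simeq\mathfrak g_1/\mathfrak z_1 .\tag{4.1.1}$$
This proves the formula.

(iii) It is enough to prove the inequality for $G$. Choose a stable $L$ with $a(L)=a(G)$. By (2.3.2) and (4.1.1),
$$d(G)=a(G)-a(M)+\dim V-(\dim\mathfrak z_0-\dim\hat A_G).$$
By **1.6** there is an open orbit in $V$, and $\hat A_G$ acts trivially. So $\dim V\le\dim\mathfrak z_0-\dim\hat A_G$. If $G$ is stable, both sides are $0$.

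The function $a$ is increasing, so by (i) the maximum of $d$ is $a(G)-a(M)$. The last assertion now follows from (i). $\square$

Keep the notation of **4.1** (ii). Let $Z\subseteq H$ be the connected group with Lie algebra $\mathfrak z_0$, and $W_0$ its Weyl group with respect to $\hat A_L$. Each element of $W_0$ is induced by an element of the Weyl group of $(H,\hat A_M)$. The latter group is generated by reflections $s_\beta\in W(M)$. Hence $W_0\subseteq W(L)$.

For a regular cocharacter $\xi$ of $\hat A_L$, put
$$c_\xi=\prod_{\langle\lambda,\xi\rangle<0}(1-t^{-\lambda})^{\dim V_\lambda}\Big/\prod_{\langle\alpha,\xi\rangle>0}(1-t^\alpha),$$
where $\alpha$ runs over the roots of $Z$.

**4.2 Lemma:** *One has $\mathrm{Tr}_{W_0}(\mathcal Ac_\xi)\subseteq\mathcal A$. There exist $\xi$ and $z\in\mathcal A$ such that $\mathrm{Tr}_{W_0}(zc_\xi)$ is a unit if and only if all elements of $V$ are nilpotent.*

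*Proof:* Let $B_\xi\subseteq Z$ be the Borel subgroup whose roots are positive on $\xi$. Let $V_+$ be the sum of the weight spaces of $V$ which are positive on $\xi$, and $\mathcal E$ the vector bundle on $Z/B_\xi$ with fibre $V/V_+$.

Let $Y'\subseteq Y_L$ be the lattice of weights which are integral on the coroots of $Z$. It contains the weights of $V$. Its index is prime to $\ell$, because $W_0$ preserves $Y_L$ and no root lies in $\ell Y_L$. So $k[Y']$ is dense in $\mathcal A$, and generates $\mathcal A$ as a module over $\mathcal A^{W_0}$.

An element $f\in\mathbb Z[Y']$ defines a virtual sum $\mathcal L_f$ of line bundles on $Z/B_\xi$. By the fixed point formula of Atiyah and Bott, $\mathrm{Tr}_{W_0}(fc_\xi)$ lies in $\mathbb Z[Y']$, and its value at $t=1$ is the integer
$$\sum_j(-1)^j\chi\big(Z/B_\xi,\ \mathcal L_f\otimes\textstyle\bigwedge^j\mathcal E^*\big).\tag{4.2.1}$$
This identity can be reduced modulo $\ell$, which proves the first assertion.

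Suppose that some $v\in V$ is not nilpotent. Then no conjugate of $v$ lies in $V_+$, so $v$ defines a section of $\mathcal E$ without zeros. Its Koszul complex is exact, and (4.2.1) vanishes for all $f$ and $\xi$. Hence all the traces lie in $\mathfrak m$.

Suppose now that all elements of $V$ are nilpotent. Take $v$ in the open orbit and complete it to a graded $\mathfrak{sl}_2$-triple with neutral element $h$; take $h=0$ if $V=0$. We may assume that $h\in\mathrm{Lie}\,\hat A_L$. Let $P_h\subseteq Z$ be the parabolic subgroup on whose Lie algebra $h$ has eigenvalues $\geq0$. Let $V_{\ge2}$ be the sum of the eigenspaces of $h$ in $V$ with eigenvalue at least $2$.

By $\mathfrak{sl}_2$-theory, $P_hv$ is dense in $V_{\ge2}$, and $P_h$ contains the stabilizer of $v$ in $Z$. So $Z\times^{P_h}V_{\ge2}$ has a dense orbit which maps isomorphically onto $Zv$. Its other orbits have smaller dimension and cannot map onto $Zv$.

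Choose $\xi$ regular and close to the direction of $h$, so that $B_\xi\subseteq P_h$ and $V_{\ge2}\subseteq V_+$. The fibre of $Z\times^{B_\xi}V_{\ge2}\to V$ over $v$ is then $P_h/B_\xi$, and by homogeneity the map is smooth along it. Thus $v$ defines a regular section, with zero scheme $P_h/B_\xi$, of the bundle with fibre $V/V_{\ge2}$. Put
$$f=\prod_{\langle\lambda,\xi\rangle>0,\ \lambda(h)\le1}(1-t^{-\lambda})^{\dim V_\lambda}.$$
For this $f$, the integer (4.2.1) is the Euler characteristic of the Koszul complex of that section. It equals $\chi(P_h/B_\xi,\mathcal O_{P_h/B_\xi})=1$. So the trace is a unit. $\square$

**4.3 Proposition:** *Suppose that $L$ is stable and that $\pi_L$ is cuspidal. Then $(L,\pi_L)$ is the cuspidal support of $\pi_G$ if and only if $a(L)=a(G)$.*

*Proof:* By **3.3** and **4.1** (ii), $c_Q$ equals $c=c_{\xi_Q}$ up to a unit. In view of **3.2** and **4.2**, we have to show that $\mathrm{Tr}_{W_\tau}(\mathcal Ac)$ contains a unit if and only if $\mathrm{Tr}_{W_0}(\mathcal Ac)$ does.

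By **1.2**, each $1-t^\lambda$ generates a prime ideal of $\mathcal A$, and two weights give the same ideal exactly when they are proportional. So the poles of $c$ are simple. They lie along the divisors $t^\alpha=1$ for those roots $\alpha$ of $Z$ to which no weight of $V$ is proportional. This set $\Sigma$ of roots is stable under $W_0$.

Let $\alpha\in\Sigma$. By **3.2**, $c$ belongs to the inverse different of $\mathcal A$ over $\mathcal A^{W_\tau}$. So this extension is ramified at $(1-t^\alpha)$, and some $w\ne1$ in $W_\tau$ acts trivially on $\mathcal A/(1-t^\alpha)$. Then $wy-y\in\mathbb Q\alpha$ for all $y\in Y_L$. Both $w$ and $s_\alpha$ lie in the finite group $W(L)$, so $w=s_\alpha$.

Thus $W_1=W_0\cap W_\tau$ contains $s_\alpha$ for every $\alpha\in\Sigma$. A trace $\mathrm{Tr}_{W_1}(zc)$ has at most simple poles along the mirrors of these reflections, and it is invariant under them. So it lies in $\mathcal A$.

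Let $W'$ be $W_0$ or $W_\tau$. If $\mathrm{Tr}_{W_1}(\mathcal Ac)\subseteq\mathfrak m$, then also $\mathrm{Tr}_{W'}(\mathcal Ac)\subseteq\mathfrak m$. Otherwise, after dividing by a $W_1$-invariant unit, we find $z$ with $\mathrm{Tr}_{W_1}(zc)=1$. Then $\mathrm{Tr}_{W'}(zc)=[W':W_1]$, which is a unit by (ℓ). $\square$

**4.4 Theorem:** *Assume* (ℓ). *The following conditions are equivalent.*

*(i) The representation $\pi_G$ is cuspidal.*

*(ii) The group $G$ is stable for the grading of **2.3**.*

*(iii) One has $d(G)>d(L)$ for every proper Levi subgroup $L\supseteq M$.*

*In general, $(L,\pi_L)$ is the cuspidal support of $\pi_G$ for each $L\supseteq M$ which is minimal among the Levi subgroups maximizing $d$.*

*Proof:* Conditions (ii) and (iii) are equivalent by **4.1** (iii).

We prove that (i) and (ii) are equivalent by induction on $\dim A_M/A_G$. Both hold if $G=M$. Assumption (ℓ) passes to Levi subgroups, and $\mathfrak g^L$ is the graded algebra attached to $L$. So we may assume that, for $L\neq G$, the representation $\pi_L$ is cuspidal exactly when $L$ is stable.

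By (1.4.1) and **4.3**, $\pi_G$ then fails to be cuspidal if and only if there is a stable $L\ne G$ with $a(L)=a(G)$. By **4.1** (i), this happens if and only if $G$ is not stable.

Finally, a minimal $L$ maximizing $d$ is stable and satisfies $a(L)=a(G)$, by **4.1** (iii). So $\pi_L$ is cuspidal, and **4.3** applies. $\square$

**4.5 Corollary:** *The cuspidal support of $\pi_G$ is $(M,\pi_M)$ if and only if the inequality $n(L)\le\dim A_M/A_L$, which always holds in characteristic $0$, remains true modulo $\ell$ for every $L\supseteq M$. If $L$ is minimal among the Levi subgroups for which it fails, then $\pi_L$ is cuspidal and not supercuspidal.*

*Proof:* As $d(M)=0$, both statements follow from **4.4**. $\square$

&nbsp;

**5.** We end with two families of examples and with what is not covered.

**5.1.** Let $G$ be a general linear group, and let $\sigma$ be a product of $N\geq2$ twists $\rho|\det|^{j}$, $j\in\mathbb Z$, of one integral supercuspidal representation $\rho$. Let $f$ be the number of unramified characters fixing $\rho$, and suppose that $q^f$ has order $e'\ge2$ in $k^\times$. If $m_j$ of the exponents are congruent to $j$ modulo $e'$, then
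$$n(G)=\sum_{j\in\mathbb Z/e'}\big(m_jm_{j+1}-m_j(m_j-1)\big),\qquad d(G)=1-\tfrac12\sum_{j\in\mathbb Z/e'}(m_j-m_{j+1})^2 .$$
The function $d$ is additive over the blocks of a Levi subgroup. So $\pi_G$ is cuspidal if and only if all $m_j$ equal $1$. Under (ℓ), this is Vignéras' condition that the twists form a segment of length $e'$.

**5.2.** Let $G$ be split and $\sigma$ a character of $T$. The $L$-functions are those of Tate. One may take $\theta=1$, and for $\mathfrak h$ the centralizer in $\mathrm{Lie}\,\hat G$ of the image of inertia.

Suppose that $G$ is almost simple, that $\sigma$ is unramified, and that the $e$-th power of its reduced Satake parameter is central. Then $\mathfrak g=\mathrm{Lie}\,\hat G$ with an inner grading. By [RLYG], this grading is stable exactly when it is principal and $e$ is the order of an elliptic regular element of the Weyl group. For $E_8$, the representation $\pi_G$ is therefore cuspidal exactly when
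$$e\in\{2,3,4,5,6,8,10,12,15,20,24,30\}$$
and $\sigma$ is congruent to a conjugate of the square root of the modulus character.

Ramified characters, wild ones included, are treated in the same way. For $G_2$, a character whose restriction to the maximal compact subgroup of $T$ has order $2$ gives $\mathfrak h=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. If $e=2$, a suitable unramified twist has $d(G)=2$ and $d(L)\le1$ for $L\ne G$. Its generic constituent is then cuspidal.

**5.3.** Assumption (ℓ) cannot simply be dropped. If $q\equiv1$ modulo $\ell$, the principal series of $\mathrm{GL}_\ell(F)$ induced from the trivial character has a generic cuspidal constituent [Vg], although the reduced $\mu$-function is constant.

The theorem also concerns only the generic constituent. The other constituents are invisible to the functor $\mathcal W$, and we do not determine which of them are cuspidal.

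&nbsp;
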